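\documentclass[a4paper,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gb}{\mathfrak b}
\newcommand{\gd}{\mathfrak d}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak n}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\KS}{\mathrm{KS}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\scal}[2]{\langle#1,#2\rangle}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{pro}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}

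\begin{document}

\title{Power Series Expansions at Ramified Primes\\
and the Non-Vanishing of Central $L$-Values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi$ be the automorphic representation of a newform of weight $2$, and let $K$ be an imaginary quadratic field of large discriminant $-D$ and class number $h$. We study the central values $L(\pi_K\otimes\xi,\frac12)$ of sign $+1$, for Hecke characters $\xi$ of infinite order. For trivial central character and $D$ prime, we show that at most $(\frac34+o(1))h$ unramified characters, counted up to conjugation and over all infinity types together, give a vanishing value. Hence a positive proportion of the values is non-zero in every non-zero infinity type. For arbitrary $D$, central character and conductor we obtain $D^{1/2-\epsilon}$ non-zero values in every non-zero infinity type, as conjectured by Burungale and Tian. In higher even weight the same holds in the indefinite range, outside a bounded number of infinity types. The proof interpolates the expansion of a modular form at a CM point $p$-adically for the primes $p$ dividing $D$. To include a sparse set of discriminants we use the recent zero-free half-plane for Dirichlet $L$-functions.

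\medskip\noindent
2020 Mathematics Subject Classification 11F67, 11G15, 11G18
\end{abstract}

\section*{Introduction}
Let $\pi$ be the unitary automorphic representation attached to a newform of even weight $k$, level $N$ and central character $\omega_\pi$, and let $K$ be an imaginary quadratic field of discriminant $-D$ and class number $h$. Mori \cite{Mori} expanded a form in $\pi$ at the CM points of a modular or Shimura curve. He showed that pairing the coefficients with a Hecke character $\xi$ of $K$ produces a square root of $L(\pi_K\otimes\xi,\frac12)$, and asked whether this description can be used to estimate how many of these values are non-zero.

Fix $c\geq1$. For an even integer $w$ let $\Xi_w$ be the set of Hecke characters $\xi$ of $K$ of conductor $c\cO_K$ with $\xi|_{\A^\times}=\omega_\pi^{-1}$ and $\xi_\infty(z)=(z/|z|)^w$, and put
$$
\cN_w=\#\{\xi\in\Xi_w : L(\pi_K\otimes\xi,\tfrac12)\neq0\}.
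$$
Mori's range is $w\geq k$, with root number $+1$. Burungale and Tian \cite[Conjecture 1.1]{BT} conjectured that $\cN_w\gg D^{1/2-\epsilon}$ when the sign is $+1$, and suggested that a positive proportion of the values is non-zero. They proved that $\cN_w\to\infty$ with $D$, extending work of Burungale and Hida \cite{BH} based on the Andr\'e--Oort conjecture. The method of Michel and Venkatesh \cite{MV}, which combines equidistribution with subconvexity, gives a small power of $D$. In this way Nordentoft \cite{Nor} obtains $\cN_w\gg D^{1/1058}$ in level $1$ for $D\gg w^{22+\epsilon}$, and similar bounds in square-free level. A positive proportion is known for the class group $L$-functions, which have degree $2$ \cite{Yang}, but the analogous second moment in degree $4$ is not available. For fixed $K$, the non-triviality of anticyclotomic $p$-adic $L$-functions \cite{Hsieh} gives, under suitable hypotheses, the finiteness of the number of vanishing values, but no bound for it.

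Our main result (theorem \ref{th:main}) treats all infinity types at once. Suppose that $k=2$, $\omega_\pi=1$, $c=1$, and that $D$ is prime. Then each $\Xi_w$ has $h$ elements, and we prove that
\begin{equation}\label{eq:i1}
\sum_{w=2,4,6,\dots}\#\{\xi\in\Xi_w : L(\pi_K\otimes\xi,\tfrac12)=0\}\leq\left(\tfrac34+o(1)\right)h .
\end{equation}
So in every infinity type a proportion at least $\frac14-o(1)$ of the values is non-zero, and the proportion is at least $1-\delta$ in all but $1/\delta$ infinity types. Also, given $\xi\in\Xi_2$, at least $(\frac14-o(1))h$ class group characters $\chi$ satisfy $L(\pi_K\otimes\chi\xi^r,\frac12)\neq0$ for \emph{every} $r\geq1$. The bound \eqref{eq:i1} also holds for almost all odd Heegner discriminants prime to the discriminant of the Hecke field.

For $k=2$ and arbitrary $\omega_\pi$, $c$ and $D$ we prove that
\begin{equation}\label{eq:i2}
\cN_w\geq\left(\tfrac14-o(1)\right)|\Cl_K^{\,4}|\gg D^{1/2-\epsilon}\qquad\text{uniformly for all even } w\geq2 .
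\end{equation}
This is the conjecture of Burungale and Tian over $\Q$ in weight $2$ and sign $+1$, for every non-zero infinity type. For $k\geq4$ we obtain $\cN_w\gg D^{1/2-\epsilon}$ for all $w\geq k$ with at most $C_k$ exceptions.

The proofs need the estimate
\begin{equation}\label{eq:i3}
\lambda_K:=\frac{L'}{L}(1,\varepsilon_K)=o(\log D),
\end{equation}
where $\varepsilon_K$ is the quadratic character of $K$. Classical density theorems give \eqref{eq:i3} outside a set of discriminants with $O(Y^\epsilon)$ elements up to $Y$. For all discriminants it follows from the zero-free half-plane of the preprint \cite{QRH}, which is used nowhere else. The underlying inequality (theorem \ref{th:ineq}) keeps $\lambda_K$ explicit and assumes nothing about it.

The method is as follows. The $s$-th expansion coefficients at the points of a CM orbit form a matrix whose rank is at most $\cN_{k+2s}$. For one small value $s_0$ this rank is large, because the relevant Hecke characters have many Galois conjugates. This idea is due to Rohrlich \cite{Roh}. It is of no use for a given $w$ when the class group has much $w$-torsion, and in particular when $h$ divides $w$.

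To pass from $s_0$ to the other values of $s$ we interpolate $p$-adically. Mori does this at a fixed split prime, whereas we use all the large primes dividing $D$. At such a prime a CM point is congruent modulo $\sqrt{-D}$ to a point of the opposite CM type. We show (theorem \ref{th:interp}) that a single analytic function gives the coefficients at the first point for $T=s$ and at the second point for $T=-k-s$, and that it is bounded on a disc of radius almost $\sqrt p$. Thus each loss of rank at some $s$ gives \emph{two} zeros of an interpolated minor, and makes the minor at $s_0$ divisible by roughly $D$. For $k=2$, the Chowla--Selberg formula shows that a minor of order $n$ has size at most $D^{(3/4+o(1))n}$, and the product formula concludes.

Interpolation of Maass derivatives at non-split primes has been developed by Andreatta and Iovita \cite{AI} and by Kriz \cite{Kriz}. We need the radius and the reflection, and we prove both directly. Combining a Schwarz lemma for a determinant with the product formula is a standard device of transcendence theory \cite{Wal}.

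Some cases remain open. We prove nothing for $|w|<k$, and so nothing for characters of finite order. We cannot remove the exceptional infinity types for $k\geq4$, and we do not treat totally real base fields.

\paragraph{Notations and Conventions.}
Number fields are subfields of $\Qb\subset\C$. For a place $v$ of a number field $E$, the absolute value $|\cdot|_v$ extends the usual one on $\Q_v$, and $d_v=[E_v:\Q_v]/[E:\Q]$. For a fractional ideal $\ga$ we let $|\ga|_v$ be the absolute value of a local generator if $v$ is finite, and $1$ otherwise. The class group of $K$ is $\Cl_K$, its $n$-torsion is $\Cl_K[n]$, and its subgroup of $n$-th powers is $\Cl_K^{\,n}$. We write $(k)_n=k(k+1)\cdots(k+n-1)$ and $r^+=\max(r,0)$.

Composition with the conjugation of $K$ shows that $\cN_{-w}=\cN_w$. We call $K$ \emph{admissible} if, for some even $w\geq k$ and some $\xi\in\Xi_w$, the root number of $\pi_K\otimes\xi$ is $+1$. When $\omega_\pi=1$, $c=1$, $D>4$ and $(N,D)=1$, this means that $\varepsilon_K(N)=1$. Implied constants, and the meaning of ``$D$ large'', may depend on $\pi$, $c$ and $\epsilon$, but not on $K$.

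\section{Shimura curves and CM points}

\subsection{Moduli spaces.}\label{ss:moduli}
For the facts recalled here see \cite[\S\S1--2]{Mori} and \cite[\S4]{DT}. Let $B$ be an indefinite quaternion algebra over $\Q$ of discriminant $\Delta_B$, possibly split, and let $\cR$ be a maximal order. Fix $b_0\in\cR$ with $b_0^2=-\Delta_B$ and put $b^\dagger=b_0^{-1}\bar bb_0$. Let $M$ be a multiple of $12\Delta_B$, let $S$ be the set of primes dividing $M$, and let $U\subset\widehat\cR^\times$ be the principal congruence subgroup of level $M$.

Abelian surfaces $A$ with a right action of $\cR$ and an isomorphism $\cR/M\cR\simeq A[M]$ are classified by a smooth curve $\cX$ over $\Z[1/M]$. We denote its generic fibre by $X$, and we do not add cusps. Each such $A$ has a unique principal polarization with Rosati involution $\dagger$, and an $\cR$-linear isogeny of degree $n^2$ multiplies the polarizations by $n$. We have
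$$
X(\C)=B^\times\backslash(\C-\R)\times\widehat B^\times/U .
$$
At $[\tau,g]$ the rational homology is $B$, the adelic Tate module is $g\widehat\cR$, and $\tau$ gives the complex structure.

Choose a finite Galois extension $F/\Q$ and an idempotent $e\in B\otimes F$ of rank one with $e^\dagger=e$. On $X_F$ put $\cV=e\mathcal H^1_{\dR}$, and let $\cL\subset\cV$ be the line of invariant differentials. The bundle $\cV$ has rank $2$. It carries the Gau{\ss}--Manin connection $\nabla$ and a horizontal perfect alternating pairing $\scal\cdot\cdot$. The Kodaira--Spencer map
$$
\KS\colon\cL^{\otimes2}\longrightarrow\Omega^1,\qquad\omega^{\otimes2}\longmapsto\scal\omega{\nabla\omega},
$$
is an isomorphism. All this holds integrally outside a finite set of primes.

On $\C-\R$ the local system of $\cV$ is constant, and $\tau\mapsto\cL_\tau$ is the restriction of an isomorphism of projective lines. If $\tau$ is fixed by an imaginary quadratic subfield of $B$, the eigenlines of that field are $\cL_\tau$ and $\cL_{\bar\tau}$.

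Let $x\in X(E)$ with $E\supseteq F$. If $A_x$ has good reduction at a finite place $v$, the de Rham cohomology of its smooth model defines a norm $\|\cdot\|_v$ on $H^1_{\dR}(A_x)$ and on its tensor powers. If $v$ is infinite and $\omega$ is an invariant differential, put $\|\omega\|_v^2=|\scal\omega{\bar\omega}|_v$.

\begin{lem}\label{le:bounded}
Let $\sigma$ be a section of $\cV^{\otimes n}$ over $X_F$ and let $p$ be a prime. Then $\|\sigma(x)\|_v$ is bounded as $x$ runs over $X(\Qb)$ and $v$ over the places above $p$ at which $A_x$ has good reduction.
\end{lem}

\begin{proof}
Take $l\in\{3,4\}$ prime to $p$, and consider the moduli scheme over $\cO_F[1/l]$ of principally polarized abelian surfaces with level $l$ structure. The curve $X_F$ is finite over its generic fibre. The normalization of that scheme in $X_F$ is a model of $X_F$ of finite type. The universal surface extends to this model, and the points of good reduction are integral on it. A non-zero integer multiple of $\sigma$ extends to a section of $(\mathcal H^1_{\dR})^{\otimes n}$ over it.
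\end{proof}

\subsection{Test data and marked points.}\label{ss:marked}
Let $\pi^B$ be the Jacquet--Langlands transfer of $\pi$ to $B$. A cusp form of weight $k$ on $X$ is a section $f$ of $(\Omega^1)^{\otimes k/2}$, and we denote its adelic lift by $\phi_f$.

\begin{dfn}
A \emph{test datum} consists of a curve $X$ as above with $Nc\mid M$, together with
\begin{enumerate}
\item a quadratic \'etale algebra $K_S$ over $\Q_S=\prod_{p\in S}\Q_p$, an embedding $\jmath\colon K_S\to B_S$, and a divisor $m$ of $M$ with $\jmath(m\cO_{K_S})\subseteq\cR_S$;
\item a character $\chi_S$ of $\cO_{K_S}^\times$ of conductor $c$;
\item a non-zero cusp form $f$ of weight $k$ on $X$, defined over $\Qb$, such that $\phi_f\in\pi^B$ and $\phi_f(g\jmath(u))=\chi_S(u)^{-1}\phi_f(g)$ for $u\in\cO_{K_S}^\times$.
\end{enumerate}
Suppose given an isomorphism $K\otimes\Q_S\simeq K_S$, and put $\cO=\Z+m\cO_K$. A \emph{marked point} is a point $x\in X(\Qb)$ with an embedding $\iota\colon\cO\to\mathrm{End}_\cR(A_x)$ such that some isomorphism $\cR_S\simeq\prod_{p\in S}T_pA_x$ of right $\cR_S$-modules lifts the level structure and carries left multiplication by $\jmath$ to $\iota$. It is \emph{positive} if $\cO$ acts on the invariant differentials through the inclusion $\cO\subset\Qb$.
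\end{dfn}

\begin{lem}\label{le:data}
There is a finite set of test data such that every admissible $K$ has a positive marked point for one of them.
\end{lem}

\begin{proof}
Let $S$ be the set of primes dividing $6Nc$, and let $\xi\in\Xi_w$, $w\geq k$, have root number $+1$. By the theorem of Tunnell and Saito \cite[Theorem 1.3]{YZZ} there is a quaternion algebra $B\supset K$, ramified only at primes dividing $N$, such that every $\pi^B_v\otimes\xi_v$ has a non-zero $K_v^\times$-invariant functional. It is indefinite because $w\geq k$.

Let $\chi_S$ be the restriction of $\xi$ to $\cO_{K_S}^\times$. There are finitely many possibilities for $(B,K_S,\chi_S)$ up to isomorphism, and for each of them we fix $\jmath$. The functionals above show that the compact group $\jmath(\cO_{K_S}^\times)$ has an eigenvector of character $\chi_S^{-1}$ in $\pi^B_S$. Tensor it with the spherical vectors outside $S$ and with a holomorphic vector at infinity. For suitable $m$ and $M$ supported on $S$ this gives $f$. We may take $f$ algebraic, since the conditions on it are eigenvalue conditions for algebraic correspondences.

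Now embed $K$ in $B$. Choose $g\in\widehat B^\times$ such that $g_S^{-1}\alpha g_S=\jmath(\alpha)$ for $\alpha\in K$, and $g_p^{-1}\cO_Kg_p\subseteq\cR_p$ for $p\notin S$. If $\tau$ is either fixed point of $K^\times$, then $[\tau,g]$ is marked, and one of the two choices is positive.
\end{proof}

From now on we fix a test datum, and enlarge $F$ so that $f$ is defined over $F$. Let $\Sigma$ be a finite set of primes containing $S$ and all $p\leq2k+3$, outside which $f$ and the structures of \S\ref{ss:moduli} are integral. It does not depend on $K$.

Let $\cI$ be the monoid of integral ideals of $\cO_K$ prime to $DM$. For a marked point $x$ and $\ga\in\cI$, let $x_\ga$ be the marked point given by the quotient
$$
\varphi_\ga\colon A_x\longrightarrow A_x/A_x[\ga\cap\cO],
$$
which has degree $(\mathrm N\ga)^2$. It is positive if $x$ is, and $(x_\ga)_\gb=x_{\ga\gb}$. If $x=[\tau,g]$, then $x_\ga=[\tau,a^{-1}g]$, where $a$ is a finite idele generating $\ga$ with $a_S=1$. If $\alpha\equiv1\bmod M^2$, then $x_{(\alpha)}=x$ and $\varphi_{(\alpha)}=\iota(\alpha)$. By Shimura's reciprocity law, every conjugate of $x$ over $K$ is of the form $x_\gb$.

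\section{Expansions of modular forms}

\subsection{Power series expansion.}\label{ss:exp}
Let $x$ be a point of $X_F$ with values in a field, and let $(\omega,\eta)$ be a basis of $\cV_x$ with $\omega\in\cL_x$. Extend $\omega$ and $\eta$ to horizontal sections on the formal neighbourhood of $x$. There $\cL$ is spanned by $\omega+z\eta$ for a unique function $z$, and
\begin{equation}\label{eq:KS}
\KS\big((\omega+z\eta)^{\otimes2}\big)=\scal\omega\eta\,dz .
\end{equation}
Thus $z$ is a local parameter, which we call the \emph{period parameter} of $(\omega,\eta)$. Write
$$
f=\sum_{s\geq0}c_s(x;\omega,\eta)\frac{z^s}{s!}\,(dz)^{k/2}.
$$
With $w=k+2s$ we have
\begin{equation}\label{eq:scale}
c_s(x;\lambda\omega,\mu\eta)=(\mu/\lambda)^{w/2}c_s(x;\omega,\eta).
\end{equation}

At a marked point we take for $\eta$ an eigenvector of $\cO$. Define $\omega_\ga$ and $\eta_\ga$ by $\varphi_\ga^*\omega_\ga=\omega$ and $\varphi_\ga^*\eta_\ga=\eta$, let $z_\ga$ be their period parameter, and put
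$$
c_s(\ga)=c_s(x_\ga;\omega_\ga,\eta_\ga),\qquad
\rho_s(x)=\mathrm{rank}\,\big(c_s(\ga\gb)\big)_{\ga,\gb\in\cI}.
$$
By \eqref{eq:scale} the rank does not depend on the choice of $\omega$ and $\eta$.

\begin{pro}\label{pr:rank}
Let $x$ be a marked point, positive or not. The function $c_s$ is a linear combination, with non-zero coefficients, of a finite set $\Psi_s$ of characters of $\cI$, and
$$
\rho_s(x)=|\Psi_s|\leq\cN_{k+2s}.
$$
\end{pro}

\begin{proof}
Write $x=[\tau_0,g]$, with $g_S$ conjugating $\iota$ to $\jmath$, and choose $g_\infty$ with $g_\infty i=\tau_0$. The isogenies $\varphi_\ga$ are the identity on rational homology. Hence all the $z_\ga$ are the same constant multiple of $(\tau-\tau_0)/(\tau-\bar\tau_0)$. The Taylor coefficients in this variable are the Maass derivatives \cite[Proposition 17]{Zag}. So, if $\phi_s\in\pi^B$ is obtained from $\phi_f$ by raising the weight $s$ times, then
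\begin{equation}\label{eq:adelic}
c_s(\ga)=C\,\phi_s(a^{-1}g_\infty g)
\end{equation}
with $C\neq0$ independent of $\ga$.

The function $a\mapsto\phi_s(ag_\infty g)$ on $\A_K^\times/K^\times$ transforms by $\omega_\pi$ under $\A^\times$, by $\chi_S^{-1}$ under $\widehat\cO_K^\times$, and by $(z/|z|)^{\pm w}$ under $\C^\times$. It is therefore a linear combination of the characters $\xi^{-1}$ with $\xi\in\Xi_{\mp w}$. The coefficient of $\xi^{-1}$ is a toric period of a vector of $\pi^B$ against $\xi$. By Waldspurger's theorem (\cite{Wald}, \cite[Theorem 1.4]{YZZ}) it vanishes if $L(\pi_K\otimes\xi,\frac12)=0$. Finally, $\rho_s(x)=|\Psi_s|$ by the linear independence of characters.
\end{proof}

\subsection{Galois conjugation.}
Let $x$ be a positive marked point, with $\omega$ and $\eta$ algebraic. By \eqref{eq:scale}, every $\psi\in\Psi_s$ satisfies
\begin{equation}\label{eq:type}
\psi((\alpha))=(\alpha/\bar\alpha)^{w/2}\qquad\text{for }\alpha\equiv1\bmod M^2 .
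\end{equation}
So $\psi(\ga)$ is algebraic, and it generates the ideal $(\ga/\bar\ga)^{w/2}$.

\begin{lem}\label{le:galois}
The set $\Psi_s$ is stable under $\Gal(\Qb/FK)$.
\end{lem}

\begin{proof}
If $\sigma$ fixes $FK$, then $\sigma x=x_\gb$ for some $\gb$, and $\sigma\omega$, $\sigma\eta$ are multiples of $\omega_\gb$, $\eta_\gb$. Hence $\sigma(c_s(\ga))=\lambda c_s(\ga\gb)$, with $\lambda\neq0$ independent of $\ga$. Compare the decompositions of the two sides into characters.
\end{proof}

\begin{pro}\label{pr:source}
Let $D$ be large. Then $\rho_0(x)\geq1$. If $\rho_s(x)\geq1$ and $w=k+2s$, then $\rho_s(x)\geq|\Cl_K^{\,2w}|$.
\end{pro}

\begin{proof}
The components of $X(\C)$ are indexed by a quotient of $(\Z/M\Z)^\times$, on which $\ga$ acts through its norm. For $D$ large we have $K\not\subset\Q(\mu_M)$, so the norms cover $(\Z/M\Z)^\times$. Ideals in distinct classes give distinct points. Each component therefore contains at least $h/M$ of the points $x_\ga$. On some component $f$ has only finitely many zeros, which proves the first claim.

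For the second claim let $\psi\in\Psi_s$ and $L=F\Q^{\rm ab}$. On principal ideals $\psi$ takes values in $L$. So $\sigma\mapsto\sigma\psi/\psi$ is a homomorphism from $\Gal(\Qb/L)$ to the dual of $\Cl_K$. The annihilator of its image is the group $\mathcal T$ of classes of ideals $\ga$ with $\psi(\ga)\in L$. By lemma \ref{le:galois} we get $|\Psi_s|\geq[\Cl_K:\mathcal T]$, and it suffices to prove that $\mathcal T\subseteq\Cl_K[2w]$.

Let $\Gal(L/\Q)$ act on $L^\times$ by $\sigma*y=\sigma(y)^{\varepsilon_K(\sigma)}$, and suppose that $\gamma=\psi(\ga)\in L$. By \eqref{eq:type} some power $\gamma^n$ is invariant. Thus $\sigma\mapsto(\sigma*\gamma)/\gamma$ is a cocycle with values in the twisted module $\mu_n$. Let $n'$ be the order of its class.

The subgroup $\Gal(L/F)$ is central, and central elements act trivially on cohomology. So the integers by which its elements act on $\mu_n$ are congruent to $1$ modulo $n'$. In other words, the usual action of $\Gal(L/F)$ on $\mu_{n'}$ is given by $\varepsilon_K$. If $n'>2$ this gives $F(\mu_{n'})=FK$, which bounds $n'$ and leaves finitely many possibilities for $K$.

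Hence $n'\leq2$ for $D$ large. Then $\gamma^2\zeta$ is invariant for some root of unity $\zeta$, and so lies in $K$. It generates $(\ga/\bar\ga)^w$, whose class is that of $\ga^{2w}$.
\end{proof}

The next two results are needed only for part 3 of theorem \ref{th:main}. We say that $D$ is \emph{$Q$-spaced} if $0$ and the numbers $\sqrt D/d$, for $d\mid D$ and $d<\sqrt D$, are at mutual distance at least $Q$.

\begin{lem}\label{le:spaced}
For every $Q$, the $Q$-spaced integers have density one.
\end{lem}

\begin{proof}
Consider $Y/\log Y<D\leq Y$. By \cite[Theorem 1]{Ford}, only $o(Y)$ of these integers have a divisor in $(\sqrt Y/\log^4Y,\sqrt Y]$. For the others, $\sqrt D/d\geq\log^3Y$ for every divisor $d<\sqrt D$.

Put $\delta=\log^{-2}Y$. If two divisors of $D$ have ratio $v/u\in(1,1+\delta]$ in lowest terms, then $uv\mid D$. This happens for at most $\sum_{u\leq Y}\delta u\cdot Y/u^2=o(Y)$ integers. The remaining integers are $(\log Y)$-spaced.
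\end{proof}

\begin{pro}\label{pr:full}
Let $k=2$, $\omega_\pi=1$ and $c=1$. There is a constant $Q$ with the following property. Suppose that the primes dividing $N$ split in $K$, and that $D$ is large, odd, $Q$-spaced and prime to the discriminant of the Hecke field of $\pi$. Then, for one of finitely many test data, there is a positive marked point $x$ with $\rho_0(x)=h$.
\end{pro}

\begin{proof}
Take $B=\mathrm M_2(\Q)$ and $m=1$, let $\jmath(\cO_{K_S})$ lie in the Eichler order of level $N$, and let $f$ be the pull-back of the newform on $X_0(N)$. The idempotent $e$ is rational, so we may take for $F$ the Galois closure of the Hecke field, which is totally real. A positive marked point exists as in lemma \ref{le:data}.

The set $\Psi_0$ is contained in the set $\Psi$ of the $h$ ideal characters with $\psi((\alpha))=\alpha/\bar\alpha$ for all $\alpha$. Each class in $\Cl_K[2]$ contains exactly one ideal $\gd$ of norm $d\mid D$ with $d<\sqrt D$, and $\psi(\gd)=\pm1$. Call two elements of $\Psi$ equivalent if they agree on these ideals. Each equivalence class has $|\Cl_K^{\,2}|$ elements and is stable under $\Gal(\Qb/K)$. We show that it is a single Galois orbit over $L=FK$, and that it meets $\Psi_0$. By lemma \ref{le:galois} this gives $\Psi_0=\Psi$.

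For $D$ large the only roots of unity in $L$ are $\pm1$. Suppose that $\gamma=\zeta\psi(\ga)\in L$ for some root of unity $\zeta$. A power of $\gamma$ lies in $K$, so its conjugates over $K$ are $\pm\gamma$. Hence $\gamma\in\sqrt l\,K$, with $l$ square-free and $\sqrt l\in F$. Since $\gamma$ generates $\ga/\bar\ga$, every prime factor of $l$ ramifies in $K$ as well as in $F$. Thus $l=1$, the class of $\ga$ lies in $\Cl_K[2]$, and $\psi(\ga)\in K$.

It follows that the group $\Gamma$ generated by $L^\times$ and the values of $\psi$ satisfies $[\Gamma:L^\times]=|\Cl_K^{\,2}|$, and that its only roots of unity are $\pm1$. Kneser's theorem \cite{Kne} states that $[L(\Gamma):L]=[\Gamma:L^\times]$, provided that the roots of unity of odd prime order in $\Gamma$ lie in $L$, and that $1+i\in\Gamma$ only if $i\in L$. Both conditions hold, so the orbit of $\psi$ is its whole equivalence class.

The images of the $x_\ga$ in $X_0(N)$ are the Heegner points $\C/\mathfrak c\to\C/\mathfrak c\gn^{-1}$, for a fixed ideal $\gn$ with $\cO_K/\gn\simeq\Z/N\Z$. After translating $x$ we may assume that it corresponds to $\mathfrak c=\gn$. Choose $\ga_d\in\cI$ in the class of $\gd$. Then $x_{\ga_d}$ corresponds to $\gd\gn$, and so to a point of imaginary part $y_d=\sqrt D/(2Nd)$. By \eqref{eq:adelic} and the Fourier expansion of $f$,
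$$
|c_0(\ga_d)|=C\,y_d\,e^{-2\pi y_d}\big(1+O(e^{-2\pi y_d})\big),
$$
with $C>0$ independent of $d$. If $Q$ is large, the term with the largest $d$ exceeds the sum of all the others. Therefore $\sum_d\psi(\ga_d)^{-1}c_0(\ga_d)\neq0$ for every $\psi\in\Psi$. By orthogonality, $\Psi_0$ contains a character equivalent to $\psi$.
\end{proof}

\subsection{The size of the coefficients.}
Let $x$ be a positive marked point. We work over a number field $E\supseteq FK$ over which the objects under discussion are defined and have good reduction everywhere. Put
$$
\varpi=m\sqrt{-D},\qquad J=\iota(\varpi)^*,\qquad
\|dz\|_v=\frac{\|\omega\|_v^2}{|\scal\omega\eta|_v}.
$$
By \eqref{eq:scale}, the number $|c_s(x;\omega,\eta)|_v\|dz\|_v^{w/2}$ does not change when $\omega$ and $\eta$ are rescaled.

\begin{pro}\label{pr:size}
\begin{enumerate}
\item $-\sum_vd_v\log\|dz\|_v=\frac12\log D+\lambda_K+O(1)$.
\item $\|dz_\ga\|_v=|\bar\ga/\ga|_v\,\|dz\|_v$ for all $\ga\in\cI$ and all $v$.
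\item Fix $s$ and put $w=k+2s$. If $v$ is infinite or lies above $\Sigma$, then $|c_s(x;\omega,\eta)|_v\|dz\|_v^{w/2}$ is bounded independently of $K$, $x$ and $v$. If $v$ lies above a prime $p\notin\Sigma$ with $p\nmid D$, it is at most $1$.
\end{enumerate}
\end{pro}

\begin{proof}
1. Fix a unit $u\in B\otimes F$ with $ue=(1-e)u$. On invariant differentials the operator norms of $e$, $u$ and $u^{-1}$ are bounded independently of $x$, and they are at most $1$ outside a fixed finite set of places of $\Q$. At infinity this holds because adjoints are given by $\dagger$. Thus the sum equals $-\sum_vd_v\log\|\omega\wedge u\omega\|_v+O(1)$, which is the stable Faltings height of $A_x$ up to $O(1)$.

The period lattice $\Lambda$ of $A_x$ has index at most $m^4$ in $\cO_K\Lambda$, which is a direct sum of two fractional ideals. So $A_x$ has an isogeny of bounded degree to a product of two elliptic curves with multiplication by $\cO_K$. By the Chowla--Selberg formula (see \cite{Col}), each of them has Faltings height $\frac14\log D+\frac12\lambda_K$ plus an absolute constant.

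2. We have $\scal{\omega_\ga}{\eta_\ga}=\scal\omega\eta/\mathrm N\ga$, and likewise $\|\omega_\ga\|_v^2=\|\omega\|_v^2/\mathrm N\ga$ for infinite $v$. If $v$ lies above $p$, choose $\alpha\in\ga\cap\cO$ generating this ideal at $p$. Then $\iota(\alpha)$ is $\varphi_\ga$ followed by an isogeny of degree prime to $p$. Hence $\|\omega_\ga\|_v=\|\omega\|_v/|\ga|_v$.

3. Let $v$ be infinite. The norm $\|\cdot\|_v$ on the cotangent bundle is $\mathrm{SL}_2(\R)$-invariant, so on each component it is a constant multiple of the hyperbolic norm. The finitely many conjugates of the cusp form $f$ are bounded for this norm. We may scale $z$ to be the coordinate of the unit disc centred at $x$, and then Cauchy's inequality gives the bound.

Let $v$ be finite, and scale so that $\|\omega\|_v=1$ and $\scal\omega\eta=1$. Choose an integral class $y$ with $\scal\omega y=1$. Then $\eta=e(\varpi-J)y/(2\varpi)$. Hence $\|\eta\|_v\leq1$ if $p\notin\Sigma$ and $p\nmid D$. Above $\Sigma$ the norm $\|\eta\|_v$ is bounded, because $D$ is free of fourth powers.

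View $f$ as a section of $\cL^{\otimes k}$ by means of $\KS$, and let
$$
\Theta=(1\otimes\KS^{-1})\nabla\colon\cV^{\otimes n}\longrightarrow\cV^{\otimes(n+2)}.
$$
Since $\eta$ is horizontal, \eqref{eq:KS} gives $\scal{\Theta\sigma}{\eta^{\otimes(n+2)}}=\frac d{dz}\scal\sigma{\eta^{\otimes n}}$. Therefore
$$
c_s(x;\omega,\eta)=\scal{\Theta^sf(x)}{\eta^{\otimes w}}.
$$
The section $\Theta^sf$ is integral outside $\Sigma$, and lemma \ref{le:bounded} bounds it above $\Sigma$.
\end{proof}

\section{$p$-adic interpolation}
In this section $x$ is a positive marked point and $p$ is a prime with $p\mid D$ and $p\notin\Sigma$. We fix an embedding $\Qb\to\Qb_p$, so that $|\varpi|=p^{-1/2}$. Let $R$ be the ring of integers of a finite extension of $\Q_p$, large enough to contain $\cO_F$ and $\cO_K$ and for $(x,\iota)$ to be defined over $R$. Put $A=A_x$ and $H=H^1_{\dR}(A/R)$.

\subsection{The companion point.}

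\begin{lem}\label{le:free}
The $\cO\otimes R$-modules $H$ and $\cV_x=eH$ are free, of ranks $2$ and $1$.
\end{lem}

\begin{proof}
Let $W$ be the ring of Witt vectors of the residue field $\kappa$ of $R$. The ring $\cO\otimes W=W[\sqrt{-D}]$ is a discrete valuation ring, so the crystalline cohomology of the special fibre is free over it. Hence $H\otimes\kappa$ is free of rank $2$ over $\cO\otimes\kappa$. By Nakayama's lemma and a comparison of ranks over $R$, the module $H$ is free. The ring $\cO\otimes R$ is local, so the direct summand $eH$ is free as well.
\end{proof}

Since $\cO\otimes R=R[J]/(J^2-\varpi^2)$, the lemma gives
$$
H_\pm:=\ker(J\mp\varpi)=(J\pm\varpi)H.
$$
These are $R$-direct summands of rank $2$, they are congruent modulo $\varpi$, and $H_+$ is the Hodge filtration.

\begin{pro}\label{pr:companion}
There is a marked point $x'\in\cX(R)$, congruent to $x$ modulo $\varpi$, whose Hodge filtration is $H_-$ under the crystalline identification $H^1_{\dR}(A_{x'}/R)=H$. For $\ga\in\cI$ we have $(x_\ga)'=(x')_\ga$, and the isogenies $\varphi_\ga$ attached to $x$ and to $x'$ induce the same map on de Rham cohomology.
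\end{pro}

\begin{proof}
As $\frac12>\frac1{p-1}$, the ideal $\varpi R$ has topologically nilpotent divided powers. By the theorem of Grothendieck and Messing \cite[Chapter V]{Mes}, the formal lifts of $A\bmod\varpi$ correspond to the lifts of the Hodge filtration to direct summands of $H$. A homomorphism lifts exactly when it respects the filtrations.

The summand $H_-$ is stable under $\cR$ and $\cO$. It is isotropic, because the adjoint of $J$ is $-J$. So it defines a lift $A'$ to which the actions of $\cR$ and $\cO$ and the polarization extend. In particular $A'$ is algebraizable. The Tate modules of $A$ and $A'$ at the primes of $S$ are both identified with those of the special fibre. This gives $A'$ a level structure, and $x'$ satisfies the condition defining a marked point. It is defined over $\Qb$ because $A'$ has complex multiplication.

Now let $\ga\in\cI$. The map $\varphi_\ga^*$ commutes with $J$, so $\varphi_\ga\bmod\varpi$ lifts to an isogeny from $A'$ to the surface at $(x_\ga)'$. Its kernel is \'etale and has the same reduction as $A'[\ga\cap\cO]$, so the two are equal.
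\end{proof}

\subsection{The interpolating function.}
Choose a generator $y$ of $\cV_x$ over $\cO\otimes R$, and put
$$
\beta=2\varpi,\qquad\omega=(J+\varpi)y,\qquad\omega'=(J-\varpi)y=\omega-\beta y .
$$
Then $(\omega,y)$ is an $R$-basis of $\cV_x$. The vectors $\omega$ and $\omega'$ are eigenvectors of $\cO$, and they span $\cL_x$ and $\cL_{x'}$. Let $c_s(\ga)$ be the function of \S\ref{ss:exp} attached to $(x;\omega,-\omega')$, and let $c'_s(\ga)$ be the one attached to $(x';\omega',-\omega)$. Finally put
$$
\theta_p=\frac12-\frac{k+1}{p-1}>0 .
$$

\begin{thm}\label{th:interp}
For every $\ga\in\cI$ there is a power series $\Phi_\ga(T)$, convergent and bounded by $1$ on the disc $|T|\leq p^{\theta_p}$, such that for all integers $s\geq0$
$$
c_s(\ga)=\beta^{k/2}(k)_s\,\Phi_\ga(s),\qquad
c'_s(\ga)=(-\beta)^{k/2}(k)_s\,\Phi_\ga(-k-s).
$$
\end{thm}

\begin{proof}
The isogeny $\varphi_\ga$ has degree prime to $p$, so it transports $y$ to a generator of $\cV_{x_\ga}$. By proposition \ref{pr:companion} it is therefore enough to treat $\ga=(1)$.

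Let $R[[u]]$ be the completed local ring of $\cX_R$ at the reduction of $x$, with $u(x)=0$. Let $\mathcal H$ be the ring of Hurwitz series $\sum a_nu^n/n!$ with $a_n\in R$. It contains $R[[u]]$ and is stable under $d/du$, and a series with $a_0\in R^\times$ is invertible in it. Its elements converge on the disc $\mathcal D=\{|u|\leq|\varpi|\}$, which contains $x'$.

The connection matrix has entries in $R[[u]]$. So the horizontal extensions of $\omega$ and $y$ have coordinates in $\mathcal H$, and they form a basis of $\cV\otimes\mathcal H$. Evaluation of horizontal sections at $x'$ is the crystalline identification \cite[\S\S6--7]{BO}.

Let $t$ be the period parameter of $(\omega,y)$. Then $t\in\mathcal H$ and $t(0)=0$, and $dt/du$ is a unit of $\mathcal H$ because $\KS$ is an isomorphism. Hence $d/dt$ preserves $\mathcal H$, and $f/(dt)^{k/2}\in\mathcal H$. It follows that
\begin{equation}\label{eq:hurwitz}
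f=\sum_{n\geq0}b_n\frac{t^n}{n!}\,(dt)^{k/2}\qquad\text{with }b_n\in R .
\end{equation}
On $\mathcal D$ we have $|t|\leq|\varpi|$, so \eqref{eq:hurwitz} holds as an identity of analytic sections on $\mathcal D$. Define
$$
\Phi(T)=\sum_{n\geq0}\frac{b_n\beta^n}{(k)_n}\binom Tn .
$$
For $n\geq1$ the number $(k)_n$ divides $(n+k-1)!$, so
$$
\mathrm{ord}_p\big(n!\,(k)_n\big)\leq\frac{2n+k-2}{p-1}\leq\frac{kn}{p-1}.
$$
Thus the $n$-th term of $\Phi$ is bounded by $p^{-n/(p-1)}$ on $|T|\leq p^{\theta_p}$. This proves the convergence and the bound.

Let $z$ be the period parameter of $(\omega,-\omega')$ at $x$. From $\omega-z\omega'=(1-z)\omega+\beta zy$ we get $t=\beta z/(1-z)$, and \eqref{eq:hurwitz} becomes
$$
f=\beta^{k/2}\sum_{n\geq0}\frac{b_n\beta^n}{n!}\,z^n(1-z)^{-k-n}\,(dz)^{k/2}.
$$
The $s$-th derivative of $z^n(1-z)^{-k-n}$ at $0$ is $n!\binom sn(k)_s/(k)_n$. This gives the first formula.

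Let $z'$ be the period parameter of $(\omega',-\omega)$ at $x'$. From $\omega'-z'\omega=(1-z')\omega-\beta y$ we get $t=-\beta/(1-z')$, and so
$$
f=(-\beta)^{k/2}\sum_{n\geq0}\frac{b_n(-\beta)^n}{n!}\,(1-z')^{-k-n}\,(dz')^{k/2}.
$$
The $s$-th derivative of $(1-z')^{-k-n}$ at $0$ is $(k+n)_s=(k)_s(k+s)_n/(k)_n$. Since $(-1)^n(k+s)_n/n!=\binom{-k-s}n$, this gives the second formula.
\end{proof}

\section{Special $L$-values}

\subsection{An inequality for the ranks.}

\begin{thm}\label{th:ineq}
Fix $s_0\geq0$ and put $w_0=k+2s_0$. Let $D$ be large, let $x$ be a positive marked point, and let $n$ be an integer with $1\leq n\leq\rho_{s_0}(x)$. Then the sum
$$
Z=\sum_{s\geq0}\Big(\big(n-\rho_s(x)\big)^++\big(n-\cN_{k+2s}\big)^+\Big)
$$
is finite, and
$$
\big(\log D-O(\log\log D)\big)\,Z\leq n\Big(\log n+\big(\tfrac k2+2s_0\big)\log D+w_0\lambda_K+O_{s_0}(1)\Big).
$$
\end{thm}

\begin{proof}
Take $\omega$ and $\eta$ algebraic. Choose $\ga_1,\dots,\ga_n,\gb_1,\dots,\gb_n\in\cI$ such that
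$$
\Delta=\det\big(c_{s_0}(\ga_i\gb_j)\big)\neq0,
$$
and put $\gm=\prod_i\ga_i\gb_i$. For each place $v$ of a large number field let
$$
\Delta_v=|\Delta|_v\,\|dz\|_v^{nw_0/2}\,|\bar\gm/\gm|_v^{w_0/2}.
$$
This number does not change when $\omega$ and $\eta$ are rescaled. The ideal $\bar\gm/\gm$ has norm $1$. So the product formula and proposition \ref{pr:size}.1 give
\begin{equation}\label{eq:product}
\sum_vd_v\log\Delta_v=-\frac{nw_0}2\Big(\frac12\log D+\lambda_K+O(1)\Big).
\end{equation}

By proposition \ref{pr:size}.2, $\Delta_v$ is the absolute value of a determinant whose entries have absolute values $|c_{s_0}(\ga_i\gb_j)|_v\|dz_{\ga_i\gb_j}\|_v^{w_0/2}$. We apply proposition \ref{pr:size}.3 to the points $x_{\ga_i\gb_j}$, with Hadamard's inequality at infinity. This gives
\begin{equation}\label{eq:easy}
\log\Delta_v\leq
\begin{cases}
\frac n2\log n+O_{s_0}(n)&\text{if $v$ is infinite},\\
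O_{s_0}(n)&\text{if $v\mid p$, $p\in\Sigma$},\\
0&\text{if $v\mid p$, $p\notin\Sigma$, $p\nmid D$}.
\end{cases}
\end{equation}

Now let $v\mid p$ with $p\mid D$ and $p\notin\Sigma$. Such a prime exists for $D$ large. With the notation of theorem \ref{th:interp}, put
$$
\mu(T)=\det\big(\Phi_{\ga_i\gb_j}(T)\big).
$$
This series is bounded by $1$ on $|T|\leq p^{\theta_p}$. For the basis $(\omega,-\omega')$ we have $\|dz\|_v=|\beta|^{-1}$, and $\gm$ is prime to $p$. Hence
$$
\Delta_v=|\beta^{-s_0}(k)_{s_0}|^n\,|\mu(s_0)|\leq p^{ns_0/2}|\mu(s_0)| .
$$
In particular $\mu\neq0$.

At $T=s\geq0$ the matrix $(\Phi_{\ga_i\gb_j}(T))$ has rank at most $\rho_s(x)$. At $T=-k-s$ it has rank at most $\rho_s(x')$, and $\rho_s(x')\leq\cN_{k+2s}$ by proposition \ref{pr:rank}. An analytic determinant vanishes at a point to order at least the corank there. So $\mu$ has at least $Z$ zeros in $\Z$, counted with multiplicity, and $Z$ is finite.

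Write $\mu=\mu_1\prod_{i=1}^Z(T-t_i)$ with $t_i\in\Z$. The Gauss norm of radius $p^{\theta_p}$ is multiplicative, so $\mu_1$ has norm at most $p^{-\theta_pZ}$. Since $|s_0-t_i|\leq1$, we obtain
\begin{equation}\label{eq:hard}
\log\Delta_v\leq\Big(\frac{ns_0}2-\theta_pZ\Big)\log p .
\end{equation}

Finally, the odd part of $D$ is square-free and $\sum_{p\mid D}\frac{\log p}{p-1}\ll\log\log D$. Therefore
$$
\sum_{p\mid D,\ p\notin\Sigma}2\theta_p\log p=\log D-O(\log\log D).
$$
Insert \eqref{eq:easy} and \eqref{eq:hard} in \eqref{eq:product} and multiply by $2$. The result follows, since $\frac{w_0}2+s_0=\frac k2+2s_0$.
\end{proof}

\subsection{Non-vanishing.}
We first justify what was said about \eqref{eq:i3}.

\begin{lem}\label{le:lambda}
Fix $0<\delta\leq\frac18$. If $L(s,\varepsilon_K)$ has no zero in the disc $|s-2|<1+\delta$, then $\lambda_K\ll_\delta(\log D)^\alpha$ for some $\alpha<1$ depending only on $\delta$.
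\end{lem}

\begin{proof}
On this disc $\log|L(s,\varepsilon_K)|\leq O(\log D)$. By the Borel--Carath\'eodory inequality, $\log L(s,\varepsilon_K)\ll_\delta\log D$ for $|s-2|\leq1+\delta/2$. The same function is $O(1)$ for $|s-2|\leq\frac12$. The three circles theorem bounds it by $O_\delta((\log D)^\alpha)$ for $|s-2|\leq1+\delta/4$. Cauchy's inequality at $s=1$ concludes.
\end{proof}

By the density theorem \cite[Theorem 12.2]{Mon}, the hypothesis of the lemma fails for only $O_\delta(Y^{5\delta})$ fields with $D\leq Y$. Theorem 1.1 of \cite{QRH} states that no Dirichlet $L$-function vanishes for $\mathrm{Re}\,s>\frac78$. With that theorem the hypothesis holds for every $K$, and the condition on $\lambda_K$ below is automatic.

\begin{thm}\label{th:main}
Fix $\pi$, of even weight $k$, and $c\geq1$. Let $K$ run through admissible fields with $D\to\infty$ and $\lambda_K=o(\log D)$. In what follows $w$ is even.
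\begin{enumerate}
\item If $k=2$ and $n=|\Cl_K^{\,4}|$, then
$$
\sum_{w\geq2}(n-\cN_w)^+\leq\left(\tfrac34+o(1)\right)n .
$$
In particular $\cN_w\geq(\frac14-o(1))n\gg D^{1/2-\epsilon}$, uniformly for all $w\geq2$.

\item If $k=2$, $\omega_\pi=1$, $c=1$ and $D$ is prime, then
$$
\sum_{w\geq2}\#\{\xi\in\Xi_w : L(\pi_K\otimes\xi,\tfrac12)=0\}\leq\left(\tfrac34+o(1)\right)h .
$$

\item Let $k=2$, $\omega_\pi=1$ and $c=1$. The bound in part 2 also holds if the primes dividing $N$ split in $K$, and $D$ is odd, prime to the discriminant of the Hecke field, and outside a set of density zero.

\item For any even $k$ there is an integer $n\gg D^{1/2-\epsilon}$, equal to $h$ when $D$ is prime, such that
$$
\sum_{w\geq k}(n-\cN_w)^+\leq\big(C_k+o(1)\big)n .
$$
Here $C_k=\frac{k+1}4$ if $k$ is a power of $2$, and $C_k=k2^{k/2}$ otherwise. In particular $\cN_w\gg n$ for all $w\geq k$, with at most $C_k$ exceptions.
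\end{enumerate}
\end{thm}

\begin{proof}
By lemma \ref{le:data} we may fix a test datum for which $K$ has a positive marked point $x$. Suppose that $s_0$ is bounded and that $1\leq n\leq\min(h,\rho_{s_0}(x))$. Then $\log n\leq(\frac12+o(1))\log D$. By proposition \ref{pr:rank}, the sum $Z$ of theorem \ref{th:ineq} is at least $2\sum_{w\geq k}(n-\cN_w)^+$. So that theorem gives
\begin{equation}\label{eq:final}
\sum_{w\geq k}(n-\cN_w)^+\leq\Big(\frac{k+1}4+s_0+o(1)\Big)n .
\end{equation}

Suppose now that $w_0=k+2s_0$ is a bounded power of $2$ and that $\rho_{s_0}(x)\geq1$. By proposition \ref{pr:source} we may take $n=|\Cl_K^{\,2w_0}|$. By genus theory $|\Cl_K[2w_0]|\leq(2w_0)^\nu\ll D^\epsilon$, where $\nu$ is the number of prime factors of $D$. Hence $n\gg D^{1/2-\epsilon}$ by Siegel's theorem. If $D$ is prime, then $h$ is odd and $n=h$.

If $k$ is a power of $2$, proposition \ref{pr:source} allows us to take $s_0=0$. This proves part 4 for such $k$, and part 1. Part 2 follows, because then $|\Xi_w|=h=n$ for every $w$. For part 3, use lemma \ref{le:spaced} and proposition \ref{pr:full}, and apply \eqref{eq:final} with $s_0=0$ and $n=h$.

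For the remaining $k$, first apply theorem \ref{th:ineq} with $s_0=0$ and $n=1$. It gives $Z\leq\frac k2+o(1)$. So for $D$ large there are at most $k/2$ values of $s$ with $\rho_s(x)=0$. Among the $k/2+1$ smallest powers of $2$ exceeding $k$ there is therefore one, say $w_0=k+2s_0$, with $\rho_{s_0}(x)\geq1$. It satisfies
$$
\frac{k+1}4+s_0<\frac{w_0}2<k2^{k/2},
$$
and \eqref{eq:final} gives the inequality of part 4.

Finally, choose $\delta>0$ with $(\lfloor C_k\rfloor+1)(1-\delta)>C_k$. For $D$ large, that inequality leaves at most $C_k$ values of $w$ with $\cN_w\leq\delta n$.
\end{proof}

\end{document}
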